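\documentclass{article}
\title{Finitary isomorphism for Gibbs random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate,fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\cR{\mathcal{R}}
\def\cP{\mathcal{P}}
\def\eps{\varepsilon}
\newcommand{\1}{\mathbf{1}}

\begin{document}
\maketitle

\begin{abstract}
We show that a countable-state process on $\Z^d$ satisfying a mild local condition is finitarily isomorphic to an IID process as soon as its product with some independent process is. This extends the theorem of Rudolph and Spinka on renewal processes to processes without renewals and to all dimensions. In particular, the Ising, Potts and random-cluster models are finitarily isomorphic to IID processes exactly when they have a unique phase, which includes the critical Ising model. The same conclusion holds for Markov random fields with exponential weak spatial mixing, and for equilibrium states of H\"older potentials on mixing shifts of finite type.
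\end{abstract}

\section{Introduction}

Let $X=(X_v)_{v\in\Z^d}$ and $Y=(Y_v)_{v\in\Z^d}$ be \textbf{processes}, that is, translation-invariant random fields with values in Polish spaces. Countable spaces are always discrete. We call $Y$ a \textbf{finitary factor} of $X$ if $Y=F(X)$ for an equivariant map $F$ whose restriction to some set of full measure is continuous. For countable-state processes, this means that $Y_0$ can almost surely be read from finitely many coordinates of $X$. If $F$ has an inverse of the same kind, the processes are \textbf{finitarily isomorphic}. A process is \textbf{finitarily Bernoulli} if it is finitarily isomorphic to a countable-state IID process. A \textbf{noise} is an IID process of uniform variables on $[0,1]$.

Let $X$ take values in a countable set $A$. A \textbf{switch} for $X$ is a pair of distinct patterns $a^0,a^1\in A^C$ on a finite set $C\subset\Z^d$ with the following property. The event $X_C\in\{a^0,a^1\}$ has positive probability and, conditionally on this event and on $X_{C^c}$, the probability $g(X)$ that $X_C=a^1$ satisfies
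\begin{equation}\label{eq:switch}
\theta\le g(x)\le 1-\theta\qquad\text{and}\qquad |g(x)-g(x')|\le\sum_{u\notin C}c_u\1_{\{x_u\ne x'_u\}}
\end{equation}
for $x,x'$ in a set of full conditional measure, where $\theta>0$ and $(c_u)$ is summable. For example, a non-constant mixing renewal process has a switch with $g$ constant. A Gibbs measure of a summable pair interaction on a finite alphabet has a switch on a single site.

\begin{thm}\label{thm:main}
Let $X$ be a countable-state process on $\Z^d$ having a switch. The following are equivalent.
\begin{enumerate}[(i)]
\item $X$ is finitarily Bernoulli.
\item $(X,Y)$ is finitarily Bernoulli for some process $Y$ independent of $X$.
\item $(X,U)$ is finitarily isomorphic to a noise, where $U$ is a noise independent of $X$.
\end{enumerate}
\end{thm}

Condition (iii) involves no entropy bookkeeping, and it is often easy to check. We verify it for three classes of processes, two of which need a definition.

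Consider spins in a finite totally ordered set, indexed by $\Z^d\times\{1,\dots,k\}$ so that edge models are included. A translation-invariant specification, defined for all boundary conditions, is \textbf{monotone} if its kernels are stochastically increasing in the boundary condition. It has a \textbf{unique phase} if its plus and minus states coincide.

For a finite-state process $X$ and a box $C$, let $\gamma_C(X)$ be the conditional law of $X_C$ given $X_{C^c}$. We call $X$ \textbf{summable} if, for each box $C$, there is a summable $(c_u)$ such that $\|\gamma_C(x)-\gamma_C(x')\|\le\sum_{u\notin C}c_u\1_{\{x_u\ne x'_u\}}$ on a set of full measure, where $\|\cdot\|$ is total variation. Every finite-state Markov random field is summable. We call $X$ \textbf{coalescent} if, for every $\eps>0$, there are a box $C$ and a law $\kappa$ on $(A\cup\{*\})^C$, with at most $\eps|C|$ stars in expectation, such that for almost every $x$ the laws $\kappa$ and $\gamma_C(x)$ can be coupled to agree off the stars.

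\begin{thm}\label{thm:classes}
Each of the following is finitarily Bernoulli.
\begin{enumerate}[(a)]
\item A countable-state mixing renewal process on $\Z$ with exponential return time.
\item A Gibbs measure, having a switch, of a monotone specification on $\Z^d$ with a unique phase.
\item A summable coalescent process on $\Z^d$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:models}
Each of the following is finitarily Bernoulli.
\begin{enumerate}[(1)]
\item The ferromagnetic Ising model on $\Z^d$ with summable translation-invariant couplings, whenever it has a unique Gibbs measure. This includes the nearest-neighbor model at every $\beta\le\beta_c$.
\item For $d\ge2$, the ferromagnetic Potts model whenever it has a unique Gibbs measure, and the random-cluster model with $q\ge1$ whenever its free and wired measures coincide.
\item A finite-state Markov random field on $\Z^d$, $d\ge2$, with exponential weak spatial mixing.
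\item The equilibrium state of a H\"older potential on a mixing one-dimensional shift of finite type.
\end{enumerate}
\end{cor}

The range in (2), and in (1) for the nearest-neighbor model, is optimal. Outside it, the measures are not even finitary factors of IID processes~\cite{BS,Smix,HS}.

A countable-state Markov chain is finitarily Bernoulli if and only if it is a finitary factor of an IID process~\cite{R82,S25}. This equivalence fails in higher dimensions, and the independence in Theorem~\ref{thm:main}(ii) cannot be dropped.

\begin{prop}\label{prop:example}
For every $d\ge2$, there is a countable-state Markov random field on $\Z^d$, having a switch, which is a finitary factor of an IID process but is not finitarily Bernoulli.
\end{prop}

\noindent\textbf{Background and discussion.}
Keane and Smorodinsky showed that entropy classifies finite-state IID processes, and also finite-state mixing Markov chains, up to finitary isomorphism~\cite{KS1,KS2}. Smorodinsky~\cite{Sm} treated finitely dependent processes. Rudolph characterized the finitarily Bernoulli processes on $\Z$~\cite{R81} and deduced Theorem~\ref{thm:classes}(a) for finite entropy~\cite{R82}. Spinka~\cite{S25} found a short proof which also covers infinite entropy. Part (a) is thus exactly the main theorem of~\cite{S25}, and we include it to show that it is a special case of Theorem~\ref{thm:main}. The proof in~\cite{S25} matches renewal states of different processes. Such states are generally absent in Corollary~\ref{cor:models}(4), and they have no counterpart for the Ising model in dimension two or more.

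For lattice models, earlier work gives finitary \emph{factor} maps from IID processes. These were constructed by van den Berg and Steif~\cite{BS} for the Ising model, by Spinka~\cite{Smix} under spatial mixing, and by Harel and Spinka~\cite{HS} for monotone models. A finitary isomorphism does not follow, since Gabor~\cite{G} found a finitary factor of an IID process which is not finitarily Bernoulli. The closest result to ours is due to Meyerovitch and Spinka~\cite{MS}: a countable-state finitary factor $X$ of an IID process has a joining $(X,X')$ which is finitarily Bernoulli, with $X'$ of arbitrarily small entropy. Theorem~\ref{thm:main} removes $X'$ when it can be taken independent of $X$. We have not found any part of Corollary~\ref{cor:models} in the literature in this generality, nor a proof that the planar Ising model is finitarily Bernoulli at any $\beta>0$.

We use the relative isomorphism theorem of~\cite{MS} throughout, and our partial codes follow that paper. The constructions of isomorphisms with a noise combine coupling from the past~\cite{PW}, as used in~\cite{BS,Smix,HS}, with the idea behind Fill's algorithm~\cite{F} of recovering the driving randomness from a sample. Proposition~\ref{prop:example} adapts Gabor's obstruction.

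Our method gives no bound on the coding radius; see~\cite{G2} for what is known for IID processes. We do not know whether Theorem~\ref{thm:main} holds without a switch, or whether the field in Proposition~\ref{prop:example} can have finitely many states.

\section{Proof of Theorem~\ref{thm:main}}

For jointly stationary processes, we write $Y\preceq X$ if $Y$ is a finitary factor of $X$, and $X\approx Y$ if also $X\preceq Y$. We write $X\otimes Y$ for the pair $(X,Y)$ when asserting that its components are independent. The letters $U$ and $V$, with any decorations, denote noises. By interleaving binary digits and subdividing intervals, a noise is finitarily isomorphic to a countable product of noises, and to the product of a noise with any countable-state IID process.

The proof has two steps. The first reduces the auxiliary noise to an IID process of small entropy. The second finds room for such a process inside $X$.

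\begin{prop}\label{prop:reduce}
Let $Y$ and $Y'$ be mixing countable-state processes with $Y\otimes U\approx Y'\otimes U'$. For every $\eps>0$, there are countable-state IID processes $B,B'$ on the same probability space such that
\[ Y\otimes B\approx Y'\otimes B'\qquad\text{and}\qquad h(B)\le H(Y'_0\mid Y)+\eps .\]
\end{prop}

\begin{prop}\label{prop:split}
Let $X$ be a countable-state process having a switch, with $X\otimes U\approx V$. Then $X\approx W\otimes B$ for a countable-state process $W$ and a non-constant countable-state IID process $B$.
\end{prop}

We shall use two results of Meyerovitch and Spinka on $\Z$-processes~\cite[Theorems 3.1 and 3.2]{MS}. The first is that countable-state IID processes of equal entropy, finite or infinite, are finitarily isomorphic. Applied on each horizontal line, it holds on $\Z^d$ too, and we call it the \emph{isomorphism theorem}. We need the second only in the following case. Let $L$ be an aperiodic ergodic countable-state process. Let $Y$ and $\tilde Y$ be countable-state processes, each having independent coordinates given $L$, with the law at $n$ determined by $L_n$. If $H(Y_0\mid L)=H(\tilde Y_0\mid L)$, then there is a finitary isomorphism between $(L,Y)$ and $(L,\tilde Y)$ which fixes $L$.

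\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (i) implies (ii). Assume (ii). Then the product of $(X,Y)$ with a noise is finitarily isomorphic to a noise. Hence so is the product $Z$ of a noise with countably many independent copies of $(X,Y)$. Adding an independent copy of $X$ to $Z$ only relabels its components, which gives (iii). (This is the classical Eilenberg swindle.)

Assume (iii), and write $X\approx W\otimes B$ by Proposition~\ref{prop:split}. A noise absorbs $B$, so $W$ also satisfies (iii). Proposition~\ref{prop:reduce}, with $Y'$ constant, gives IID processes $D,D'$ with $W\otimes D\approx D'$ and $h(D)<h(B)$. By the isomorphism theorem, $B$ is finitarily isomorphic to $D\otimes D''$ for some IID process $D''$. Thus $X$ is finitarily isomorphic to $D'\otimes D''$.
\end{proof}

Before proving the propositions, we collect some tools. Write $\Lambda_r:=[-r,r]^d\cap\Z^d$. For a countable-state $G$, say that $F$ \textbf{$\eps$-determines} $G$ if there is $Q\preceq F$ with $Q_0\in\{G_0,*\}$ almost surely and $\P(Q_0=*)\le\eps$. If this holds for every $\eps>0$, then $G\preceq F$. We also use the following consequence of the definitions.
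\begin{quote}
$(\dagger)$ Suppose that $G\preceq(F,Z)$, with $G$ and $Z$ countable-state. For every $\eps>0$ there is $\eps'>0$, depending only on $\eps$ and the law of $(F,G,Z)$, such that any $F'\succeq F$ which $\eps'$-determines $Z$ also $\eps$-determines $G$.
\end{quote}
Indeed, with high probability, $G_0$ is determined by $F$ and the values of $Z$ in a fixed box.

\begin{lemma}\label{lem:fill}
Let $(W,Y)$ be mixing, with $Y$ countable-state. Suppose that the $Y_v$ are independent given $W$, and that their conditional laws $L_v$ form a countable-state finitary factor $L$ of $W$. Then $(W,Y)\approx W\otimes B$ for a countable-state IID process $B$. Moreover, $(L,Y)\approx(L,B)$ through a map depending only on the law of $L$.
\end{lemma}

\begin{proof}
If $L$ is constant, take $B=Y$. Otherwise its restriction to a horizontal line is mixing and aperiodic. Apply the second result above on each line, with $\tilde Y$ an IID process independent of $L$. Given $W$, the outputs on different lines are independent and have a fixed IID law.
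\end{proof}

We often apply this lemma to a partition into finite cells, recording the contents of each cell at its lexicographically first site.

\begin{lemma}\label{lem:product}
A countable product of independent countable-state IID processes is finitarily Bernoulli.
\end{lemma}

\begin{proof}
We first show that a non-constant countable-state IID process $B$ is an infinite product of non-constant finite-state IID processes. By the isomorphism theorem, we may assume that $B_0$ has support $\N$. Lemma~\ref{lem:fill} gives $B\approx\min(B,m)\otimes B'$ with $B'$ non-constant. Repeat with $B'$, and so on. By $(\dagger)$, the successive values of $m$ can be chosen so that the first $i$ pieces $\frac1i$-determine $B$. This gives the claim.

It remains to compare two such infinite products with the same total entropy $h\in(0,\infty]$. Cut $[0,h)$ at the partial sums of both sequences of entropies. This divides the entropy of each factor into finitely many parts. Splitting each factor accordingly, by the isomorphism theorem, turns both products into the same one.
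\end{proof}

\begin{lemma}\label{lem:markers}
Let $M$ be a non-constant mixing countable-state process, and let $R,\eps>0$. The following can be constructed as finitary factors of $M$.
\begin{enumerate}[(a)]
\item Finitely many disjoint sets, of total density at least $1-\eps$, each having its points at mutual distance greater than $R$.
\item A partition into cells of bounded diameter such that the cell of the origin contains $\Lambda_R$ with probability at least $1-\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Almost surely $M$ has no non-zero period. So for large $n$, with probability greater than $1-\eps$, the pattern $M_{\Lambda_n}$ cannot occur at two sites within distance $R$. The occurrences of finitely many such patterns give (a). For (b), take the Euclidean Voronoi cells of one such set with a much larger separation $R'$, breaking ties lexicographically. They are bounded, convex, and contain balls of radius $R'/2$. Hence only an $O(R/R')$ fraction of each lies within distance $O(R)$ of its boundary. Finally, break the cells whose diameter exceeds a large constant into singletons.
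\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
We begin with a single step. Let $F$ be mixing and countable-state, let $G\preceq F\otimes U$ be countable-state, and let $\eta>0$. We claim that
\[ F\otimes U\approx F\otimes B\otimes U^+, \]
where $B$ is a countable-state IID process, $(F,B)$ $\eta$-determines $G$, and $B$ is a factor of $(F,G,J)$ for some process $J$ with $H(J_0)\le\eta$.

Split off from $U$ an IID process $M$ with $0<H(M_0)\le\eta/2$. Let $D_v$ consist of the first $r$ binary digits of the remaining noise at $v$. For large $r$, a map with window $\Lambda_r$ applied to $(F,M,D)$ returns either $G_v$ or $*$, the latter with small probability. Take a partition from Lemma~\ref{lem:markers}(b) applied to $M$. Let $Q_v$ be the output of the map if $v+\Lambda_r$ lies in the cell of $v$, and $*$ otherwise. We may arrange that $\P(Q_0=*)\le\eta$ and $H(\1_{\{Q_0=*\}})\le\eta/2$.

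Given $(F,M)$, the restriction of $Q$ to a cell is a function of the restriction of $D$ to that cell. Two applications of Lemma~\ref{lem:fill} therefore give
\[ (F,M,Q)\approx(F,M)\otimes B^1\qquad\text{and}\qquad (F,M,D)\approx(F,M,Q)\otimes B^2 .\]
Take $B:=(M,B^1)$ and $J_v:=(M_v,\1_{\{Q_v=*\}})$, and combine $B^2$ with the unused digits to form $U^+$. This proves the claim.

Now apply the claim alternately to the two sides of $Y\otimes U\approx Y'\otimes U'$, each time using the noise left over from the previous step on that side. Starting from $F^0:=Y$ and $G^0:=Y'$, we obtain
\[ F^k=F^{k-1}\otimes B^k\qquad\text{and}\qquad G^k=G^{k-1}\otimes B'^k, \]
where $F^k$ $\eta_k$-determines $G^{k-1}$, $G^k$ $\eta_k$-determines $F^k$, and $\eta_k:=2^{-k-1}\eps$. Since $\eta_k\to0$,
\[ Y\otimes B^1\otimes B^2\otimes\cdots\approx Y'\otimes B'^1\otimes B'^2\otimes\cdots .\]
By induction, every $B^k$ and $B'^k$ is a factor of $Y$, $Y'$ and the processes $J$ used so far. The $B^k$ are independent of $Y$, so computing entropy relative to $Y$ gives $\sum_kh(B^k)\le H(Y'_0\mid Y)+2\sum_k\eta_k$. Lemma~\ref{lem:product} completes the proof.
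\end{proof}

For the second proposition, we need to exchange a weakly dependent field for a noise. Let $E,E'$ be finite sets, $\kappa$ a law on $E'$, and $\cR\subset E'\times E$. Let $\cP$ be the polytope of laws on $E$ which have a coupling with $\kappa$ supported in $\cR$.

\begin{lemma}\label{lem:weak}
There is $\delta>0$, depending only on $E,\kappa,\cR$, with the following property. Let $W$ be a countable-state process and $S$ a set such that $W_v$ determines whether $v\in S$. Let $Y$ be a process with $Y_v\in E$ on $S$ and $Y_v=\circ$ off $S$. Suppose that the conditional law $\gamma(W,Y)$ of $Y_0$ given $W$ and $(Y_u)_{u\ne0}$ lies in $\cP$ when $0\in S$, and that on a set of full measure
\begin{equation}\label{eq:weak}
\|\gamma(w,y)-\gamma(w',y')\|\le\sum_u b_u\1_{\{w_u\ne w'_u\}}+\sum_{u\ne0}c_u\1_{\{y_u\ne y'_u\}},
\end{equation}
where $\sum b_u<\infty$ and $\sum c_u\le\delta$. Then:
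\begin{enumerate}[(a)]
\item $(W,Y)\otimes U\approx W\otimes V$.
\item $(W,Y)\otimes U\approx(W,Y')\otimes K\otimes U'$, where $(W,Y')$ has the law of $(W,Y)$, the process $K$ is IID with marginal $\kappa$, and $(K_v,Y_v)\in\cR$ for all $v\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order $\Z^d$ lexicographically. Let $\pi_v$ be the conditional law of $Y_v$ given $W$ and $(Y_u)_{u<v}$, and write $\pi_0=\pi(W,Y)$. By convexity, $\pi_v\in\cP$ for $v\in S$. Set $c_0:=0$ and $\hat c:=\sum_{n\ge0}c^{*n}$, so that $\sum_{u\ne0}\hat c_u\le\delta/(1-\delta)$. We claim that on a set $\Omega$ of full measure,
\begin{equation}\label{eq:past}
\|\pi(w,y)-\pi(w',y')\|\le\sum_u(\hat c*b)_u\1_{\{w_u\ne w'_u\}}+\sum_{u<0}\hat c_u\1_{\{y_u\ne y'_u\}} .
\end{equation}
This is Dobrushin's comparison argument~\cite{D}. Consider the conditional laws of $Y$ given $(w,y_{<0})$ and given $(w',y'_{<0})$. For a coupling of them, let $p_v$ be the probability of disagreement at $v$. By compactness, some coupling minimizes $\sum_v2^{-|v|}p_v$. Resampling the pair of values at a site $v\ge0$ from an optimal coupling of their conditional laws preserves both marginals and changes only $p_v$. Minimality and~\eqref{eq:weak} thus give, for every $v$,
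\[ p_v\le\1_{\{v<0,\ y_v\ne y'_v\}}+\sum_ub_u\1_{\{w_{v+u}\ne w'_{v+u}\}}+\sum_uc_up_{v+u} .\]
Iterating this bound at $v=0$ yields~\eqref{eq:past}.

For $\pi\in\cP$, choose a coupling $\lambda_\pi$ of $\kappa$ and $\pi$ supported in $\cR$. We can make $\lambda_\pi$ Lipschitz in $\pi$ by triangulating $\cP$ and interpolating between choices made at the vertices. Divide $[0,1]$ into consecutive intervals of lengths $\lambda_\pi(e',e)$, labelled by the pairs $(e',e)$ in lexicographic order. The first label $k(t)$ of a point $t$ does not depend on $\pi$. Let $I(\pi,e)$ be the set of points with second label $e$; it has measure $\pi(e)$. For $v\in S$, let $V_v$ be the $U_v$-quantile of the uniform law on $I(\pi_v,Y_v)$. For $v\notin S$, let $V_v:=U_v$.

Given $W$ and $(Y_u,U_u)_{u<v}$, the variable $V_v$ is uniform. Hence $V$ is a noise independent of $W$. Also $(k(V_v),Y_v)\in\cR$ for $v\in S$. By~\eqref{eq:past}, and since quantile functions are continuous off finitely many points, $V\preceq(W,Y,U)$.

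We now recover $Y$ from $(W,V)$ in stages. At stage $0$, only the values off $S$ are known. For $v\in S$, let $\Pi^n_v\subset\cP$ be the set of values of $\pi_v$ over all configurations in the translate of $\Omega$ which agree, within $v+\Lambda_n$, with $W$ and with those $Y_u$, $u<v$, that are known at stage $n$. As $\pi$ ranges over $\Pi^n_v$, each endpoint of the subdivision stays in a smallest closed interval. These intervals have total length at most $\ell\operatorname{diam}\Pi^n_v$, where $\ell=\ell(E,\kappa,\cR)$. If $V_v$ avoids them, then it determines $Y_v$, which we declare known at stage $n+1$.

The values known at any stage form a finitary factor of $(W,V)$. Moreover, $\Pi^n_v$ depends only on $W$ and $(V_u)_{u<v}$, so it is independent of $V_v$. Let $q_n$ be the probability that $Y_0$ is unknown at stage $n$. By~\eqref{eq:past},
\[ q_{n+1}\le\ell\tfrac{\delta}{1-\delta}\,q_n+o(1). \]
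For small $\delta$, this forces $q_n\to0$. Thus $Y\preceq(W,V)$, and then $U$ is recovered continuously as well. This proves (a).

For (b), write $U\approx U^1\otimes U^2$. Apply the map in (a) to $(W,Y,U^1)$, obtaining $V$, and apply its inverse to $(W,U^2)$, obtaining $Y'$ and a noise. Then split off $K_v:=k(V_v)$ from $V$.
\end{proof}

Our applications of Lemma~\ref{lem:weak} all have the same form. We have disjoint blocks $C_v\subset v+\Lambda_s$, indexed by a set $S$ with mutual distances greater than $R$. The process $W$ records $S$, the shapes of the blocks, and a process $X$ off the blocks, while $Y_v$ records the contents of $C_v$. Changing $X$ on a set $Z$ changes the conditional law of $Y_0$ by at most $\sum_{z\in Z}\tilde c_z$, with $\tilde c$ summable. Then~\eqref{eq:weak} holds with a summable $b$ and with $c_u=\1_{\{|u|>R\}}\sum_{z\in u+\Lambda_s}\tilde c_z$. So the lemma applies once $R$ is large in terms of $s$, $\tilde c$ and $\delta$.

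\begin{proof}[Proof of Proposition~\ref{prop:split}]
Let $C\subset\Lambda_r$, $a^0$, $a^1$ and $\theta$ be as in the definition of a switch. Note that $X$ is mixing and non-constant.

\smallskip\noindent\emph{Step 1: a sparse set of switches.}
By mixing, there is $\eta>0$ with $\P(X_0\ne X_v)\ge3\eta$ for all $v\ne0$. Some map of $V$ with a bounded window $\eta$-determines $X$. Consider the event that this map determines both $X_u$ and $X_{u-v}$ and that they differ. It has probability at least $\eta$, and as $u$ varies, each such event shares coordinates of $V$ with boundedly many others. Hence the probability that $X_u=X_{u-v}$ for all $u$ in a given set of $n$ sites decays exponentially in $n$, uniformly in $v\ne0$.

If $|v|_\infty\le R+r$, the set $\Lambda_R\setminus C$ overlaps its translate by $v$ in at least $(R-r+1)^d-2|C|$ sites. By a union bound, with probability tending to $1$ as $R\to\infty$, the pattern $X_{\Lambda_R\setminus C}$ cannot occur at two sites within $\ell^\infty$-distance $R+r$. Fix a large $R$ and such a pattern $p$ which has positive probability jointly with the event $X_C\in\{a^0,a^1\}$. Let $S$ be the set of $v$ such that $X$ shows $p$ on $v+(\Lambda_R\setminus C)$ and shows $a^0$ or $a^1$ on $v+C$. We view the latter choice as a bit, the \emph{switch at $v$}.

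Flipping switches in $S$ destroys no point of $S$, by the separation. It creates none either, since the operation can be reversed. Thus, given $S$ and everything else, the switch at a point of $S$ has the conditional law described by~\eqref{eq:switch}.

The law of $\1_S$ has no atoms. Using occurrences of nested patterns in $\1_S$, choose finitary factors $S=S_1\supset S_2\supset\cdots$ of $S$ whose densities decrease strictly to $0$. Let $W^j$ record $S_j$ and the values of $X$ off $S_j+C$. Then $W^j\preceq W^{j+1}$ and $X\approx(W^j)_{j\ge1}$. If $R$ is large, Lemma~\ref{lem:weak}(a), with $E=\{0,1\}$ and trivial $\kappa$, gives
\begin{equation}\label{eq:relative}
X\otimes U\approx W^j\otimes V^j\qquad\text{for every }j.
\end{equation}

\noindent\emph{Step 2: extracting an IID process.}
We claim that for each $j$ there is a non-constant finite-state IID law such that, for every $\eps>0$, we can realize
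\begin{equation}\label{eq:extract}
X\otimes U\approx W^j\otimes B\otimes U',\qquad\text{where $B$ has this law and $W^{j+1}$ $\eps$-determines $B$.}
\end{equation}
The point is that the law does not depend on $\eps$. Let $T:=S_j\setminus S_{j+1}$ have density $\rho>0$. Fix $\alpha\in(0,\frac1{10})$ with $2^\alpha(1-2\theta)^{1/4}<1$, and fix $i$ such that $S_i$ has density less than $\alpha\rho/4$. It suffices to produce fair bits $(Z_v)_{v\in S_i}$, independent given $W^j$, such that $X\otimes U\approx(W^j,Z)\otimes U'$ and $W^{j+1}$ $2\eps$-determines $Z$. Indeed, Lemma~\ref{lem:fill} converts $Z$ into $B$ by a map independent of $\eps$, and $(\dagger)$ applies.

Choose $\ell$ with $(1-\theta)^\ell\le\eps$. Let $m\ge\ell$ be large and $k:=\lceil\alpha m\rceil$. There is a $k\times m$ matrix $\Gamma$ over $\mathbb F_2$ in which every non-trivial sum of rows has at least $m/4$ ones, since a random matrix fails with probability at most $2^ke^{-m/8}$. For $y\in\{0,1\}^{m+\ell}$, let $\phi(y):=*$ if the last $\ell$ bits are all $1$, and $\phi(y):=\Gamma(y_1,\dots,y_m)$ otherwise. If the bits of $y$ are independent with means in $[\theta,1-\theta]$, then Fourier inversion gives, for $z\in\{0,1\}^k$ and large $m$,
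\[ \P(\phi(y)=z)\le(1-\theta^\ell)\,2^{-k}\big(1+2^k(1-2\theta)^{m/4}\big)\le(1-\theta^\ell/2)\,2^{-k}. \]
Fix such an $m$. A \emph{group} is a set of $m+\ell$ points of $T$ at mutual distance greater than a large constant $R'$. By~\eqref{eq:switch}, the conditional probability of one switch in a group varies by $o(1)$, as $R'\to\infty$, when the others are flipped. So the conditional law of the group's switches, given everything else, is close to a product law as above. Hence, for large $R'$, it satisfies $\P(\phi(y)=z)\le2^{-k}$ for all $z$. This says that it lies in $\cP$, where $\kappa$ is uniform on $\{0,1\}^k$ and $\cR:=\{(z,y):\phi(y)\in\{z,*\}\}$.

Apply Lemma~\ref{lem:markers}(b) to $\1_S$ and select disjoint groups greedily in each cell. At most $(m+\ell)|\Lambda_{R'}|$ points of $T$ are left in each cell, so with large cells the groups cover at least two thirds of $T$. They have bounded diameter. Two assignments of a group differing in one switch have probability ratio $g/(1-g)$, with $g$ evaluated at the corresponding translated configuration. So the conditional law of a group is a Lipschitz function of finitely many values of $g$, and it depends summably on the other coordinates of $X$. Index each group by its first site. By Lemma~\ref{lem:markers}(a), we may discard a few groups, still covering half of $T$, and divide the rest into finitely many families, each sparse enough for Lemma~\ref{lem:weak}. All these choices are finitary factors of $S$.

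Apply Lemma~\ref{lem:weak}(b) to each family in turn. This gives $X\otimes U\approx X'\otimes K\otimes U''$, where $X'$ is a copy of $X$ differing from it only in switches in $T$, and $K$ is an IID array of fair bits. Each group owns $k$ of these bits. They equal the value of $\phi$ on its switches in $X$, unless that value is $*$. Applying~\eqref{eq:relative} to $X'$, we get
\[ X\otimes U\approx W^j\otimes K\otimes V. \]
The owned bits have density at least $\frac\rho2\cdot\frac k{m+\ell}\ge\alpha\rho/4$. The process $W^{j+1}$ determines all of them except those of starred groups, which have density at most $(1-\theta)^\ell\le\eps$.

Match sites of $S_i$ to positions of owned bits as follows. Run through all pairs consisting of a displacement and a bit index, and let each unmatched site take the corresponding position if it is owned and still free. If some site stayed unmatched forever, every owned position would be taken, which is impossible by ergodicity and comparison of densities. We can therefore stop after finitely many steps, when the unmatched sites have density at most $\eps$. Give each of them a fresh bit split off from $V$. This defines $Z$, and $W^{j+1}$ $2\eps$-determines it. By Lemma~\ref{lem:fill}, the unused bits can be absorbed into the noise. This proves~\eqref{eq:extract}.

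\smallskip\noindent\emph{Step 3: each level supplies the randomness for the previous one.}
Write $B^j$ for a process with the law found in Step 2. By~\eqref{eq:relative} and~\eqref{eq:extract}, $W^{j+1}\otimes V^{j+1}\approx W^j\otimes B^j\otimes U'$, where $W^{j+1}$ $\eps_j$-determines $B^j$. For small $\eps_j$ we have $H(B^j_0\mid W^{j+1})<h(B^{j+1})$. Apply Proposition~\ref{prop:reduce} with $Y=W^{j+1}$ and $Y'=(W^j,B^j)$, add a suitable independent IID process to both sides, and use the isomorphism theorem. We obtain a joining in which
\begin{equation}\label{eq:chain}
W^{j+1}\otimes B^{j+1}\approx W^j\otimes B^j\otimes D^j,
\end{equation}
where $D^j$ is a countable-state IID process, and $W^{j+1}$ still has $W^j$ as the same factor and $\eps_j$-determines $B^j$.

Take independent $W^1,B^1,D^1,D^2,\dots$ and define $(W^{j+1},B^{j+1})$ recursively by~\eqref{eq:chain}. The sequence $(W^j)_j$ then has its original law, so it defines a copy of $X$ which is a finitary factor of $(W^1,B^1,D^1,D^2,\dots)$. Conversely, $(B^1,D^1,\dots,D^{j-1})\preceq(W^j,B^j)$ through a map which is fixed before $\eps_j$ is chosen. By $(\dagger)$, we can choose $\eps_j$ so that $W^{j+1}$ $\frac1j$-determines this tuple. Hence $X\approx W^1\otimes B^1\otimes D^1\otimes D^2\otimes\cdots$, and Lemma~\ref{lem:product} completes the proof.
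\end{proof}

\section{Proofs of the remaining results}

Constant processes are trivially finitarily Bernoulli, so we exclude them. In each part of Theorem~\ref{thm:classes}, we find a switch and verify condition (iii).

\begin{proof}[Proof of Theorem~\ref{thm:classes}(a)]
Let $s$ be the renewal state. Since $X$ is mixing and non-constant, there are two distinct excursions $w,w'$, that is, words running from one visit to $s$ until just before the next. The words $ww's$ and $w'ws$ form a switch with $g$ constant.

Retain each visit to $s$ independently with probability $\mu$, using an IID process $M$, and let $Y$ be the indicator of the retained visits. Angel and Spinka~\cite{AS} showed that for small $\mu$, the return time $T$ of $Y$ satisfies $\P(T=n)=Ce^{-cn}+O(e^{-bn})$ with $C>0$ and $b>c>0$; see also~\cite[Lemma 2.3]{S25}. Hence $f(n):=\P(T=n\mid T\ge n)$ satisfies $f(n)\le1-\eta$ for all $n$ and $f(n)\ge\eta$ for $n\ge n_0$, for some $\eta>0$ and $n_0$. Given $Y$, the pieces of $(X,M)$ between retained visits are independent, so $X\otimes M\approx Y\otimes B$ by Lemma~\ref{lem:fill}. It thus suffices to verify (iii) for $Y$.

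Let $t_n$ be the distance from $n$ to the last retained visit before $n$. Rescale $U_n$ to a uniform point $V_n$ of $[0,f(t_n)]$ if $Y_n=1$, and of $[f(t_n),1]$ otherwise. Then $V$ is a noise. If $n_0$ consecutive values of $V$ exceed $1-\eta$ and the next is below $\eta$, then $Y$ equals $1$ at that last site. From there on, $Y$ and $U$ can be read off from $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}(b)]
Order the sites lexicographically, and let $\pi_v$ be the conditional law of $X_v$ given $(X_u)_{u<v}$. Rescale $U_v$ to a uniform point $V_v$ of the interval which the quantile function of $\pi_v$ sends to $X_v$. As before, $V$ is a noise.

Fix a box $\Lambda$. For $v\in\Lambda$, let $\pi^\pm_v(x)$ be the marginal at $v$ of the kernel in $\{u\in\Lambda:u\ge v\}$, with boundary condition $x$ on the rest of $\Lambda$ and maximal, respectively minimal, spins outside $\Lambda$. These laws are increasing in $x$. Also $\pi^-_v(X)\le\pi_v\le\pi^+_v(X)$ stochastically, because $\pi_v$ is an average of marginals of the same kernel.

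Define $X^\pm$ on $\Lambda$ site by site, letting $X^\pm_v$ be the $V_v$-quantile of $\pi^\pm_v(X^\pm)$. These are exact samples from the two extremal kernels in $\Lambda$, and $X^-\le X\le X^+$ by induction. As the phase is unique, $\P(X^-_v\ne X^+_v)\to0$ when $\Lambda$ grows. Hence $X\preceq V$.

The distribution functions of $\pi_v^-(X)$ and $\pi_v^+(X)$ differ by at most the conditional probability that $X^-_v\ne X^+_v$ given $(X_u,V_u)_{u<v}$. So $\pi_v$ is squeezed between local functions of $X$ whose difference tends to $0$ in probability. It is therefore continuous on a set of full measure, and $X\otimes U\approx V$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}(c)]
Suppose that $\gamma_C(X)$ were almost surely a point mass for every box $C$. Then every partial configuration in the support of $\kappa$ would almost surely agree with $X_C$, making $X$ constant. So for some $C$, two patterns on $C$ both have conditional probability bounded below on a set of positive measure. By summability, this holds on a cylinder of positive measure in the coordinates outside $C$. Extending both patterns by this cylinder gives a switch.

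We next show that for every $\eps>0$,
\begin{equation}\label{eq:round}
X\otimes U\approx X'\otimes V,\qquad\text{where $X'$ has the law of $X$ and $V$ $2\eps$-determines $X$.}
\end{equation}
Take $C$ and $\kappa$ from the definition of coalescence, and let $\cR$ be the relation of agreeing off the stars. Split off an IID process of fair marks $M$ from $U$. Let $S$ be the set of marked sites with no other mark within a large distance $R$. Apply Lemma~\ref{lem:weak}(b) to the blocks $v+C$, $v\in S$, including $M$ in $W$. It gives $X\otimes U\approx X'\otimes M\otimes K\otimes U'$, where $X'$ is a copy of $X$ equal to it off the blocks, and $K_v$ agrees with $X$ on $v+C$ off its stars.

Repeat this many times, each time starting from the current copy of $X$ and the leftover noise. With probability at least $1-\eps$, some round has a block containing the origin. In the first such round, the value at the origin is still $X_0$, the position of the origin in its block is uniform, and $K$ is independent of the marks. So $K$ reveals $X_0$ except with probability at most $\eps$. Combining all the marks, the processes $K$ and the final noise into $V$ proves~\eqref{eq:round}.

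Now write $U\approx U^1\otimes U^2\otimes\cdots$ and $X^0:=X$. Use~\eqref{eq:round} repeatedly to get $X^{i-1}\otimes U^i\approx X^i\otimes V^i$. The $V^i$ are independent noises and finitary factors of $(X,U)$. For $j\le i$, we have $X^j\preceq(X^i,V^1,\dots,V^i)$. By $(\dagger)$, we can choose the parameter in step $i+1$ so that $(V^1,\dots,V^{i+1})$ $\frac1i$-determines $X^0,\dots,X^i$. Then every $X^j$, and hence every $U^j$, is a finitary factor of $(V^i)_i$. This gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:models}]
(1) The specification is monotone, and the two values of a single spin form a switch. For uniqueness at $\beta_c$, see~\cite{ADS} and the references there.

(2) We use standard facts from~\cite{Gr}, and may assume $0<p<1$. The random-cluster specification is monotone for $q\ge1$. Fixing three sides of a unit square to be open and letting the fourth vary gives a switch with $g=p$. So Theorem~\ref{thm:classes}(b) applies. If the Potts model has a unique Gibbs measure, then the corresponding free and wired measures coincide and have only finite clusters. In the Edwards--Sokal coupling $(\sigma,\omega)$, the edges are independent given $\sigma$, and the colors of the clusters are independent given $\omega$. Lemma~\ref{lem:fill} gives $\sigma\otimes B\approx(\sigma,\omega)\approx\omega\otimes B'$. Thus $\sigma$ satisfies (ii), and it has a single-site switch.

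(3) It is shown in~\cite{Smix} (see the discussion following Theorem 1.2 there) that for every $t<1$, the conditional laws in $\Lambda_n$ for all boundary conditions can be coupled so as to coincide on $\Lambda_{tn}$ with probability tending to $1$. More precisely, their marginals on $\Lambda_{tn}$ have a common minorant of mass $1-o(1)$. This gives coalescence.

(4) The Gibbs kernels depend on distant coordinates with exponentially small influence~\cite{Ru}, so the process is summable. It is also $\psi$-mixing~\cite{B}: events on half-lines separated by a gap of length $n$ are independent up to a factor $1\pm\psi$, where $\psi=\psi(n)\to0$. Let $C'$ be an interval $C$ with $n$ sites removed from each end. The conditional law of $X_{C'}$ given $X_{C^c}$ is then at least $(1-\psi)^2/(1+\psi)$ times its unconditional law. This gives coalescence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
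Take independent IID processes as follows: $M,M',M''$ are fair bits, $Z$ is uniform on $65^2$ symbols, and $\P(N_0=n)=2^{-n}$ for $n\ge1$. For a site $v$, let $u=v-te_1$ with $t\ge0$ minimal such that $M_u=1$. Set $Y_v:=Z_{u+(t\bmod N_u)e_1}$. The process $\tilde Y:=(Y,M',M'')$ is a finitary factor of an IID process. Since $Y_v=Z_v$ when $M_v=1$, its entropy is at least $\log65$.

Any pattern of $\tilde Y$ on $[1,n]^d$ is repeated in $m$ horizontally adjacent boxes with probability at least $c_n8^{-mn^d}$, where $c_n>0$ does not depend on $m$. Indeed, it suffices to prescribe $M,M',M''$ on these boxes, and $N,Z$ on the first one. If $\tilde Y$ were finitarily Bernoulli, it would have a finitary factor which is IID and uniform on $65$ symbols. Some pattern on some box $[1,n]^d$ would then determine at least half of the symbols of this factor in the box. Its $m$-fold repetition would have probability at most $65^{-mn^d/2}$, a contradiction for large $m$.

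It remains to recode $\tilde Y$ as a Markov random field. Let the parent of $v$ be $v+e_1$ or $v+e_2$ according to $M'_v$. The numbers of descendants of a site in successive generations perform a lazy symmetric random walk absorbed at $0$. So every site has finitely many descendants. Let $X_v$ consist of $M''_v$ and the tree formed by $v$ and its descendants, labelled by $(Y,M')$ and translated by $-v$. Then $X$ is countable-state and $X\approx\tilde Y$. Every site of a finite set has an ancestor on its outer boundary, so the values of $X$ on that boundary determine all the trees inside. The bits $M''$ are independent of everything else. Hence $X$ is a Markov random field, and flipping $M''_0$ gives a switch.
\end{proof}

\end{document}
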